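\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{exm}[thm]{Example}
\newtheorem{clm}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\rodd}{r_{\mathrm{odd}}}

\title[The Erd\H{o}s--Gy\'arf\'as function of hypergraphs]{The polynomial threshold for the Erd\H{o}s--Gy\'arf\'as function of hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{generalized Ramsey number, hypergraph, colour pattern, odd Ramsey number, graph code}
\subjclass[2020]{05C55, 05C65, 05D10}

\begin{document}

\begin{abstract}
Let $K_n^k$ be the complete $k$-graph on $n$ vertices.
Define $f_k(n,p,q)$ to be the least number of colours in an edge-colouring of $K_n^k$ in which every $p$ vertices span at least $q$ colours.
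Conlon, Fox, Lee and Sudakov proved that $f_k(n,p,q)$ grows polynomially in $n$ when $q>\binom{p-1}{k-1}$, and asked whether this range is best possible.
We show that it is, that is,
$$f_k\left(n,p,\tbinom{p-1}{k-1}\right)=n^{o(1)}\qquad\text{for all } p>k\ge 2.$$
More generally, we determine exactly which patterns of repeated colours can be avoided with $n^{o(1)}$ colours.
We deduce a conjecture of Versteegen on even-chromatic subgraphs and a conjecture of Yip on uniquely coloured edges in cliques.
\end{abstract}

\maketitle

\section{Introduction}

We write $[n]=\{1,\dots,n\}$ and let $K_n^k$ be the $k$-uniform hypergraph, or \emph{$k$-graph}, whose edges are all the $k$-subsets of $[n]$.
A \emph{colouring} always means a colouring of the edges.
Throughout, $k\ge 2$ and logarithms are to base~$2$.
In asymptotic statements $n$ tends to infinity, all other parameters are fixed, and implied constants may depend on them.

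For $p>k$ and $2\le q\le\binom pk$, the \emph{Erd\H{o}s--Gy\'arf\'as function} $f_k(n,p,q)$ is the least number of colours in a colouring of $K_n^k$ such that every $p$ vertices span at least $q$ colours.
Thus the case $q=2$ is the inverse of the multicolour Ramsey problem.
Erd\H{o}s and Gy\'arf\'as~\cite{EG} proved that $f_2(n,p,p)=n^{\Omega(1)}$ and asked whether the same is true of $f_2(n,p,p-1)$.
The answer was shown to be negative by Mubayi~\cite{Mu} for $p=4$ and by Eichhorn and Mubayi~\cite{EM} for $p=5$.
Conlon, Fox, Lee and Sudakov~\cite{CFLS1} then proved that, for every $p\ge4$,
\begin{align}
f_2(n,p,p-1)\le \exp\left(O\left((\log n)^{1-1/(p-2)}\log\log n\right)\right). \label{eqn:CFLS}
\end{align}

Much less is known for $k\ge3$.
In a second paper~\cite{CFLS2}, the same authors showed that $f_k(n,p,q)=n^{\Omega(1)}$ whenever $q>\binom{p-1}{k-1}$.
They asked whether the function is always subpolynomial at $q=\binom{p-1}{k-1}$, and confirmed this for $(k,p)=(3,4)$.
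Janzer and Janzer~\cite{JJ} settled the case $p=k+1$ for every~$k$.
We are not aware of any earlier case with $k\ge3$ and $p\ge k+2$.
Our first theorem answers the question for all $k$ and~$p$.

\begin{thm} \label{thm:EG}
Let $p>k\ge2$ be integers with $(k,p)\ne(2,3)$, and let $q=\binom{p-1}{k-1}$.
Then
\begin{align*}
f_k(n,p,q)\le\exp\left(O\left((\log n)^{1-1/(q-1)}\right)\right)=n^{o(1)}.
\end{align*}
\end{thm}

In the excluded case we have the classical bound $f_2(n,3,2)\le\lceil\log n\rceil$.
For $k=2$, Theorem~\ref{thm:EG} removes the factor $\log\log n$ from~\eqref{eqn:CFLS}.
The question above is the first of a series in~\cite{CFLS2}, in which $\binom{p-1}{k-1}$ is replaced by $\binom{p-i}{k-i}$ and $n$ by its $(i-1)$-fold iterated logarithm.
We do not treat $i\ge2$ here; see~\cite{Mu2} for one such case.

Conlon, Fox, Lee and Sudakov~\cite{CFLS2} also introduced a chromatic version of the problem for graphs.
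It asks for a colouring of $K_n^2$ with $n^{o(1)}$ colours in which any $p-2$ colour classes together form a $(p-1)$-colourable graph, and they found such colourings in the smallest cases.
We obtain them for every $p$.

\begin{prp} \label{prp:chromatic}
For every integer $h\ge2$, there is a colouring of $K_n^2$ with $\exp(O((\log n)^{1-1/h}))$ colours in which, for each $j\le h$, the union of any $j$ colour classes has chromatic number at most $j+1$.
\end{prp}

\subsection{Patterns}

A \emph{pattern} $P$ is a $k$-graph $H$ together with a partition of $E(H)$ into \emph{classes}, at least one of which has two or more edges.
A \emph{copy of $P$} in a colouring of $K_n^k$ is a copy of $H$ in which each class is monochromatic.
(Different classes may have the same colour.)
Define $f(n,P)$ to be the least number of colours in a colouring of $K_n^k$ with no copy of~$P$.

Let $\Pi$ be a partition of a set $V$.
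A $k$-subset of $V$ is \emph{crossing in $\Pi$} if its vertices lie in $k$ different parts.
Two $k$-subsets are \emph{parallel in $\Pi$} if both are crossing and they meet the same $k$ parts.

\begin{dfn} \label{dfn:chain}
A \emph{chain} on a $p$-set $V$ is a sequence $\Pi_1,\dots,\Pi_p$ of partitions of $V$ such that $\Pi_1=\{V\}$ and each $\Pi_{j+1}$ is obtained from $\Pi_j$ by splitting one part into two non-empty parts.
Two $k$-subsets of $V$ are \emph{equivalent} if they are parallel in some $\Pi_j$.
A pattern is \emph{branching} if there is a chain on its vertex set in which any two edges of the same class are equivalent.
\end{dfn}

\begin{exm}
The pattern on $K_4^2$ with classes $\{13,14,23,24\}$, $\{12\}$ and $\{34\}$ is branching, as is shown by any chain with $\Pi_2=\{\{1,2\},\{3,4\}\}$.
The pattern with classes $\{13,14,23,24\}$ and $\{12,34\}$ is not, since the pair that is split last in a chain is equivalent to no other pair.
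\end{exm}

Our main result is that this notion separates polynomial from subpolynomial growth.

\begin{thm} \label{thm:pattern}
Let $h\ge2$ and let $P$ be a pattern in which at most $h$ classes have more than one edge.
\begin{enumerate}[\rm (i)]
\item If $P$ is branching, then $f(n,P)=n^{\Omega(1)}$.
\item If $P$ is not branching, then $f(n,P)\le\exp(O((\log n)^{1-1/h}))$.
\end{enumerate}
\end{thm}

Part (i) is a routine application of the Cauchy--Schwarz inequality.
Part~(ii), and every other bound on the number of colours that we obtain by construction, comes from the following colouring.

\begin{thm} \label{thm:colouring}
For all integers $k,h\ge2$, there is a colouring of $K_n^k$ with $\exp(O((\log n)^{1-1/h}))$ colours that has the following property.
For every set $\Gamma$ of at most $h$ colours, there is a chain on $[n]$ in which any two edges of the same colour from $\Gamma$ are equivalent.
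\end{thm}

We would like to know whether the exponent $1-1/h$ in Theorem~\ref{thm:pattern}(ii) can be replaced by an absolute constant smaller than~$1$.

The proof of Theorem~\ref{thm:colouring} resembles the random construction by which Lo and Markstr\"om~\cite[Proposition~1.1]{LM} bounded the $\ell$-degree Tur\'an density from below.
In their construction, every $(\ell-1)$-set carries its own random map from the vertices to a fixed template, and each $k$-set is judged by one of these maps.
A forbidden $k$-graph is then excluded because one of its links is judged entirely by a single map.
Our template is the binary tree, and our maps are indexed by $h$-sets of labels.
Each edge chooses a label and takes its colour from all maps whose index contains that label, so any $h$ colours are again controlled by a single map.

Two of our ingredients have precedents.
Colouring a pair of words by their first difference is the basis of~\cite{Mu,CFLS1}.
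There the colour cannot afford to record the common prefix of the words, whereas ours can, for a well-chosen label.
The combination of an intersecting family with lists that are read up to their first decisive entry is inspired by work of G\"o\"os~\cite{Go} on unambiguous DNFs.
Theorem~\ref{thm:pattern} is also close in spirit to two recent results on iterated blow-ups.
Gishboliner, Hajebi and Li~\cite{GHL} proved the conjecture of~\cite{CFG} that a $3$-graph has polynomial off-diagonal Ramsey number exactly when it is iterated tripartite, and Hajebi~\cite{Ha} disproved the multicolour Erd\H{o}s--Hajnal conjecture by lexicographic amplification.
Those results require every large vertex set to contain certain edges, while here all $k$-sets must be covered by few colours that are compatible with one another.
We do not use any of these results in our proofs.

\subsection{Odd colour classes}

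Let $H$ be a graph with $e(H)\ge1$ edges.
A copy of $H$ in a colouring of $K_n^2$ is \emph{even-chromatic} if every colour appears on an even number of its edges.
Let $\rodd(n,H)$ be the least number of colours in a colouring of $K_n^2$ with no even-chromatic copy of~$H$.
This function arose in the work of Alon~\cite{Al} on graph codes.

Ge, Xu and Zhang~\cite{GXZ} conjectured that $\rodd(n,K_p^2)=n^{o(1)}$ for all~$p$.
This is trivial when $\binom p2$ is odd.
It was proved for $p=4$ by Cameron and Heath~\cite{CH}, for $p=5$ in~\cite{GXZ} and by Bennett, Heath and Zerbib~\cite{BHZ}, and for $p=8$ by Yip~\cite{Yip}.
Yip conjectured, more strongly, that with $n^{o(1)}$ colours one can make every $K_p^2$ contain some colour exactly once, and he verified this for $p=4$ and $p=5$.
We prove both conjectures, in every uniformity.

\begin{thm} \label{thm:unique}
Let $p>k\ge2$ and $h=\max\{2,\lfloor\binom pk/2\rfloor\}$.
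There is a colouring of $K_n^k$ with $\exp(O((\log n)^{1-1/h}))$ colours in which every $p$ vertices span at least $\binom{p-2}{k-2}$ colours exactly once.
\end{thm}

A graph $H$ is \emph{even-decomposable} if there are sets $V(H)=V_0\supseteq V_1\supseteq\dots\supseteq V_m=\emptyset$ such that each $V_i\setminus V_{i+1}$ is independent and each $H[V_i]$ has an even number of edges.
Versteegen~\cite{Ve} proved that $\rodd(n,H)=n^{\Omega(1)}$ for these graphs, and conjectured that $\rodd(n,H)=n^{o(1)}$ for all others.
We confirm this conjecture.

\begin{thm} \label{thm:odd}
Let $H$ be a graph that is not even-decomposable, and let $h=\max\{2,\lfloor e(H)/2\rfloor\}$.
Then $\rodd(n,H)\le\exp(O((\log n)^{1-1/h}))$.
\end{thm}

Regard the graphs on $[n]$ as a vector space over $\mathbb{F}_2$, with symmetric difference of edge sets as addition.
A \emph{linear $H$-code} is a subspace in which no member is the edge set of a copy of~$H$.
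Let $d(n,H)\,2^{\binom n2}$ be the largest size of a linear $H$-code.

\begin{cor} \label{cor:code}
Let $H$ be a graph with at least one edge.
Then $d(n,H)=n^{-\Omega(1)}$ if $H$ is even-decomposable, and $d(n,H)=n^{-o(1)}$ otherwise.
\end{cor}

Section~\ref{sec:chains} records the basic properties of chains, and Section~\ref{sec:lower} contains the proof of Theorem~\ref{thm:pattern}(i).
The colouring of Theorem~\ref{thm:colouring} is constructed in Section~\ref{sec:colouring}.
The remaining results are deduced from it in Sections~\ref{sec:cliques} and~\ref{sec:odd}.

\section{Chains} \label{sec:chains}

Let $\Pi_1,\dots,\Pi_p$ be a chain on a $p$-set $V$, where $p\ge k$.
Note that $\Pi_j$ has $j$ parts, so $\Pi_p$ consists of singletons.
For $j\ge2$, we call the two parts in $\Pi_j\setminus\Pi_{j-1}$ the \emph{new parts} of~$\Pi_j$.
For a $k$-subset $e$ of $V$, let $j(e)$ be the least $j$ such that $e$ is crossing in~$\Pi_j$.

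\begin{fact} \label{fact:chain}
The following statements hold.
\begin{enumerate}[\rm (a)]
\item Two $k$-sets $e,e'$ are equivalent if and only if $j(e)=j(e')$ and they are parallel in $\Pi_{j(e)}$.
In particular, being equivalent is an equivalence relation.
\item There are exactly $\binom{p-1}{k-1}$ equivalence classes, and at least $\binom{p-2}{k-2}$ of them consist of a single $k$-set.
\item For every non-empty $U\subseteq V$, there is a chain on $U$ in which any two equivalent $k$-subsets of $U$ remain equivalent.
\end{enumerate}
\end{fact}

\begin{proof}
Suppose that $e$ and $e'$ are parallel in $\Pi_j$.
For $i\le j$, each part $X$ of $\Pi_i$ is a union of parts of $\Pi_j$, and so $|e\cap X|=|e'\cap X|$.
Hence $j(e)=j(e')\le j$, and the two sets are parallel in $\Pi_{j(e)}$.
The converse is immediate, so (a) holds.

A set $e$ that is crossing in $\Pi_j$ has $j(e)=j$ if and only if it meets both new parts of~$\Pi_j$.
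By~(a), the classes with $j(e)=j$ therefore correspond to the choices of $k-2$ of the other $j-2$ parts.
Thus the number of classes is
\begin{align*}
\sum_{j=k}^{p}\binom{j-2}{k-2}=\binom{p-1}{k-1}.
\end{align*}
Each of the $\binom{p-2}{k-2}$ classes with $j=p$ has only one member, which proves~(b).

For (c), intersect every part with $U$, discard the empty sets, and delete repeated partitions.
The result is a chain on $U$, and parallel subsets of $U$ stay parallel.
\end{proof}

For $k=2$, the equivalence classes are the $p-1$ complete bipartite graphs that join the two new parts of $\Pi_j$, for $2\le j\le p$.

\section{A lower bound on $f(n,P)$} \label{sec:lower}

\begin{lma} \label{lma:forced}
Let $\Pi_1,\dots,\Pi_p$ be a chain on $V$ with $p\ge k$, and let $b=\binom{p-1}{k-1}$.
Let $\chi$ be a colouring of $K_n^k$ with $r$ colours, where $n\ge(2r^b)^{2^p}$.
Then there is an injection $V\to[n]$ under which equivalent $k$-sets receive the same colour.
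\end{lma}

\begin{proof}
Given an injection $\phi:\Pi_j\to[n]$ and a $k$-set $e$ that is crossing in $\Pi_j$, write $\phi(e)$ for the set of images of the parts meeting~$e$.
Call $\phi$ \emph{good} if $\chi(\phi(e))=\chi(\phi(e'))$ whenever $e$ and $e'$ are equivalent and crossing in~$\Pi_j$.
Let $N_j$ be the number of good injections on $\Pi_j$.
Then $N_1=n$, and our task is to show that $N_p>0$.

\begin{clm} \label{clm:double}
For $1\le j<p$, we have $N_{j+1}\ge N_j^2/(n^{j-1}r^b)-N_j$.
\end{clm}

\begin{proof}[Proof of claim]
Let $\Pi_{j+1}$ be obtained by splitting $X$ into $X_1$ and $X_2$.
The \emph{signature} of a good injection $\phi$ on $\Pi_j$ consists of its restriction to $\Pi_j\setminus\{X\}$, together with the colour of the image of each set of $k$ parts that includes~$X$.
There are at most $n^{j-1}r^b$ signatures.
By the Cauchy--Schwarz inequality, at least $N_j^2/(n^{j-1}r^b)-N_j$ ordered pairs $(\phi_1,\phi_2)$ of distinct good injections have the same signature.

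For such a pair, define $\psi$ on $\Pi_{j+1}$ by $\psi(X_1)=\phi_1(X)$, $\psi(X_2)=\phi_2(X)$ and $\psi=\phi_1$ on all other parts.
Then $\psi$ is an injection and it determines the pair, so it suffices to check that $\psi$ is good.
Let $e$ and $e'$ be equivalent and crossing in $\Pi_{j+1}$.
By Fact~\ref{fact:chain}(a), $j(e)=j(e')$.
If $j(e)=j+1$, then they are parallel in $\Pi_{j+1}$ and $\psi(e)=\psi(e')$.
Otherwise both are crossing in~$\Pi_j$.
In this case $\psi(e)$ is $\phi_1(e)$ or $\phi_2(e)$, and these two edges have the same colour.
The same holds for~$e'$.
Since $\phi_1$ is good,
\begin{align*}
\chi(\psi(e))=\chi(\phi_1(e))=\chi(\phi_1(e'))=\chi(\psi(e')),
\end{align*}
as required.
\end{proof}

Set $K=2r^b$.
We show by induction that $N_j\ge n^jK^{1-2^{j-1}}$, which holds for $j=1$.
If it holds for some $j<p$, then $N_j/(n^{j-1}r^b)\ge2nK^{-2^{j-1}}\ge2$.
So Claim~\ref{clm:double} gives
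\begin{align*}
N_{j+1}\ge\frac{N_j^2}{n^{j-1}K}\ge n^{j+1}K^{1-2^j}.
\end{align*}
In particular, $N_p>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pattern}(i)]
Let $P$ be a branching pattern on $p$ vertices, and apply Lemma~\ref{lma:forced} to a chain witnessing this.
Any $r$-colouring of $K_n^k$ without a copy of $P$ satisfies $(2r^b)^{2^p}>n$.
Hence $f(n,P)=n^{\Omega(1)}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:colouring}} \label{sec:colouring}

We first describe the simplest case, $k=h=2$.
Suppose that the vertices are placed at distinct leaves of a binary tree, and that each pair is coloured by the node at which its two paths from the root separate.
This colouring is governed by a single chain, but it uses $n-1$ colours.
Instead, take $T$ labels, and place the vertices at random in $\binom T2$ trees, one for each pair of labels.
For every pair of vertices, the depths of its separating nodes will add up to $O(T^2+\log n)$ over all the trees.
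So there is a label $t$ for which they add up to only $O(T+(\log n)/T)$ over the trees belonging to~$t$.
Colour the pair by $t$ and by its separating nodes in those trees.
For $T$ about $\sqrt{\log n}$, this takes $O(\sqrt{\log n})$ bits.
Any two labels share a tree, and this tree governs all colours with either label.

We now turn to general $k,h\ge2$ and $n\ge k$.
Let
\begin{align}
T=h\left\lceil(\log n)^{1/h}\right\rceil,\qquad
\mathcal{A}=\binom{[T]}{h},\qquad
D=4|\mathcal{A}|+4\log n. \label{eqn:parameters}
\end{align}
A \emph{word} is an infinite $0/1$-sequence.
For words $w$ and $w'$, let $d(w,w')\in\{1,2,\dots\}\cup\{\infty\}$ be the first position at which they differ.

\begin{lma} \label{lma:words}
There are words $w_A(v)$, for $A\in\mathcal{A}$ and $v\in[n]$, such that
\begin{align}
\sum_{A\in\mathcal{A}}d(w_A(u),w_A(v))\le D\qquad\text{for all distinct }u,v\in[n]. \label{eqn:total}
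\end{align}
\end{lma}

\begin{proof}
Choose all digits of all the words independently and uniformly at random.
Fix $u\ne v$ and let $Y_A=d(w_A(u),w_A(v))$.
The variables $Y_A$ are independent, and $\mathbb{P}(Y_A=i)=2^{-i}$ for $i\ge1$.
Thus $\mathbb{E}(2^{Y_A/2})=\sum_{i\ge1}2^{-i/2}=1+\sqrt2<4$.
By Markov's inequality and~\eqref{eqn:parameters},
\begin{align*}
\mathbb{P}\left(\sum_{A\in\mathcal{A}}Y_A>D\right)\le4^{|\mathcal{A}|}2^{-D/2}=n^{-2}.
\end{align*}
There are fewer than $n^2$ pairs $\{u,v\}$, so \eqref{eqn:total} holds with positive probability.
\end{proof}

Fix words as in Lemma~\ref{lma:words}.
For an edge $e$ of $K_n^k$ and $A\in\mathcal{A}$, set
\begin{align*}
d_A(e)=\max\{d(w_A(u),w_A(v)):u,v\in e,\ u\ne v\}.
\end{align*}
The prefixes of length $d_A(e)$ of the words $w_A(v)$ with $v\in e$ are pairwise distinct.
Let $\tau_A(e)$ be the set of these $k$ prefixes.
Each $A\in\mathcal{A}$ contains $h$ labels, so \eqref{eqn:total} implies that
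\begin{align*}
\sum_{t\in[T]}\ \sum_{A\ni t}d_A(e)=h\sum_{A\in\mathcal{A}}d_A(e)\le h\binom k2D.
\end{align*}
Hence there is a label $t\in[T]$ such that
\begin{align}
\sum_{A\ni t}d_A(e)\le B,\qquad\text{where }B=\binom k2\frac{hD}{T}. \label{eqn:label}
\end{align}

\begin{dfn} \label{dfn:colouring}
For each edge $e$ of $K_n^k$, let $t(e)$ be the least label $t$ satisfying~\eqref{eqn:label}, and give $e$ the colour
\begin{align*}
\chi(e)=\Big(t(e),\ \big(\tau_A(e)\big)_{A\in\mathcal{A},\,A\ni t(e)}\Big).
\end{align*}
\end{dfn}

\begin{fact} \label{fact:count}
The colouring $\chi$ uses $\exp(O((\log n)^{1-1/h}))$ colours.
\end{fact}

\begin{proof}
Fix $t=t(e)$ and an order on the sets $A\ni t$.
The lengths $d_A(e)$ are positive integers with sum at most $B$.
They are determined by their partial sums, which form a subset of $[\lfloor B\rfloor]$, so there are at most $2^B$ choices for them.
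Given the lengths, the prefixes have at most $kB$ digits in total.
Therefore $\chi$ uses at most $T2^{(k+1)B}$ colours.
Since $h|\mathcal{A}|/T=\binom{T-1}{h-1}\le T^{h-1}$, it follows from~\eqref{eqn:parameters} that
\begin{align*}
B\le4\binom k2\left(T^{h-1}+\frac{h\log n}{T}\right)=O\left((\log n)^{1-1/h}\right).
\end{align*}
Finally, $\log T=O((\log n)^{1-1/h})$ as $h\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:colouring}]
Let $\chi$ be as in Definition~\ref{dfn:colouring}, and let $\Gamma$ be a set of at most $h$ of its colours.
The first entries of these colours are at most $h$ labels.
As $T\ge h$, some $A\in\mathcal{A}$ contains all of them.

For $i\ge0$, let $Q_i$ be the partition of $[n]$ according to the prefix of length $i$ of $w_A(v)$.
Then $Q_0=\{[n]\}$ and each $Q_{i+1}$ refines~$Q_i$.
By~\eqref{eqn:total}, $Q_i$ consists of singletons for $i\ge D$.
Carrying out each refinement one split at a time, we obtain a chain on $[n]$ that includes every~$Q_i$.

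Suppose that $\chi(e)=\chi(e')\in\Gamma$.
Then $t(e)=t(e')\in A$, and so $\tau_A(e)=\tau_A(e')$.
This common set consists of $k$ distinct prefixes of the same length~$i$.
Thus $e$ and $e'$ are parallel in $Q_i$, and hence they are equivalent.
Together with Fact~\ref{fact:count}, this proves the theorem.
\end{proof}

\section{Patterns and cliques} \label{sec:cliques}

In each of the proofs in this section and the next, $\chi$ is the colouring given by Theorem~\ref{thm:colouring} for the relevant values of $k$ and~$h$.
By Fact~\ref{fact:chain}(c), it has the following property.
\begin{itemize}
\item[($\dagger$)] For every non-empty $U\subseteq[n]$ and every set $\Gamma$ of at most $h$ colours, there is a chain on $U$ in which any two $k$-subsets of $U$ of the same colour from $\Gamma$ are equivalent.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:pattern}(ii)]
Suppose that $\chi$ contains a copy of $P$ with vertex set~$U$.
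Let $\Gamma$ be the set of colours on the classes with more than one edge, so $|\Gamma|\le h$.
The chain given by ($\dagger$) shows that $P$ is branching, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EG}]
Since $(k,p)\ne(2,3)$, we have $q\ge3$.
Set $h=q-1$, and suppose that some $p$-set $U$ spans at most $h$ colours.
Apply ($\dagger$) with $\Gamma$ equal to the set of these colours.
Every colour class within $U$ then lies in one equivalence class, so there are at most $q-1$ equivalence classes.
However, by Fact~\ref{fact:chain}(b) there are exactly $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $U$ be a $p$-set and let $\Gamma$ be the set of colours that appear at least twice within~$U$.
Then $|\Gamma|\le h$, so we may take a chain as in~($\dagger$).
An edge whose colour is in $\Gamma$ is equivalent to some other edge.
By Fact~\ref{fact:chain}(b), at least $\binom{p-2}{k-2}$ edges within $U$ are equivalent to no other edge.
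The colour of each of them appears exactly once within~$U$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:chromatic}]
Let $G$ be the union of $j\le h$ colour classes of~$\chi$.
By ($\dagger$) with $U=[n]$, there is a chain with pairs of new parts $(X_1,Y_1),\dots,(X_s,Y_s)$, where $s\le j$, such that every edge of $G$ joins $X_a$ to $Y_a$ for some~$a$.
List these pairs in the order in which they arise in the chain.
Assign to each vertex $v$ the largest $a$ with $v\in Y_a$, or $0$ if there is none.

Consider $x\in X_a$ and $y\in Y_a$.
The value of $y$ is some $c\ge a$.
If $c=a$, then $x\notin Y_c$ because $X_a\cap Y_a=\emptyset$.
If $c>a$, then $Y_c$ arises later in the chain and meets $Y_a$, so $Y_c\subseteq Y_a$ and again $x\notin Y_c$.
Thus $x$ and $y$ receive different values, and $G$ has chromatic number at most $j+1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:odd}} \label{sec:odd}

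Let $H$ be a graph.
A chain on $V(H)$ is \emph{even} if, at each step, an even number of edges of $H$ join the two new parts.
The next lemma translates Versteegen's condition into this language.

\begin{lma} \label{lma:even}
A graph $H$ with at least one vertex has an even chain if and only if it is even-decomposable.
\end{lma}

\begin{proof}
Suppose that $V_0\supseteq\dots\supseteq V_m$ witnesses that $H$ is even-decomposable.
We may assume that the inclusions are strict.
For $i=0,\dots,m-2$ in turn, split $V_i$ into $V_i\setminus V_{i+1}$ and $V_{i+1}$.
The number of edges between these two sets is $e(H[V_i])-e(H[V_{i+1}])$, which is even.
All parts are now independent, so any completion to a chain is even.

We prove the converse by induction on $|V(H)|$, the case of one vertex being trivial.
Take an even chain, and let $\{x\}$ and $\{y\}$ be the new parts at its last step.
Then $xy\notin E(H)$.
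Obtain $H'$ from $H$ by replacing $x$ and $y$ with one vertex $z$, joined to those vertices that are adjacent to exactly one of $x$ and~$y$.
Dropping the last partition gives a chain on $V(H')$.
This chain is even, since the number of edges between any two parts is unchanged modulo~$2$.
By induction, some sequence $V'_0\supseteq\dots\supseteq V'_m$ witnesses that $H'$ is even-decomposable.

Let $V_i$ be obtained from $V_i'$ by replacing $z$, if present, with $x$ and~$y$.
Each $H[V_i]$ has an even number of edges.
Moreover, every set $V_i\setminus V_{i+1}$ is independent, except possibly the one that contains $x$ and~$y$.
Write that set as $V_i\setminus V_{i+1}=I\cup\{x,y\}$, where $x,y\notin I$.
Then $I$ is independent, and each vertex of $I$ is adjacent to both or neither of $x$ and~$y$.
It remains to pass from $H[V_i]$ to $H[V_{i+1}]$ by deleting independent sets while keeping the number of edges even.

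If the degrees in $H[V_i]$ of the vertices of $I$ have an even sum, then we delete $I$ and then $\{x,y\}$.
Otherwise, choose $w\in I$ of odd degree and first delete $I\setminus\{w\}$.
The remaining graph $G$ has an even number of edges, and $\deg_G(w)$ is odd.
If $w$ is adjacent to neither $x$ nor $y$, then we delete $\{w,x,y\}$ and are done.
So suppose that $w$ is adjacent to both.
Then
\begin{align*}
\deg_G(w)+\deg_G(x)+\deg_G(y)-2=e(G)-e(H[V_{i+1}])
\end{align*}
is even, and so exactly one of $x$ and $y$, say $x$, has even degree in~$G$.
Delete~$x$.
Now $w$ has even degree, so we delete $w$.
Finally, deleting $y$ leaves $H[V_{i+1}]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Suppose that $\chi$ contains an even-chromatic copy of~$H$.
This copy has at most $e(H)/2$ colours.
By~($\dagger$), there is a chain on its vertex set in which each of its colour classes lies in one equivalence class.
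At each step of the chain, the edges of the copy that join the two new parts therefore form a union of its colour classes, and so their number is even.
Lemma~\ref{lma:even} now implies that $H$ is even-decomposable, a contradiction.
\end{proof}

Versteegen's lower bound also follows from our lemmas.
Indeed, if $H$ is even-decomposable, then it has an even chain by Lemma~\ref{lma:even}, and Lemma~\ref{lma:forced} applied to this chain gives $\rodd(n,H)=n^{\Omega(1)}$.

The passage from colourings to codes is known (see~\cite{Al,Ve}), and we include it for completeness.

\begin{proof}[Proof of Corollary~\ref{cor:code}]
Write $r=\rodd(n,H)$ and $s=e(H)$.
By Theorem~\ref{thm:odd} and the lower bound just mentioned, it is enough to show that
\begin{align*}
\frac{1}{2r^{s-1}}\le d(n,H)\le\frac1r.
\end{align*}
Given a largest linear $H$-code, colour each edge of $K_n^2$ by the coset of the code that contains the corresponding one-edge graph.
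This uses at most $1/d(n,H)$ colours.
An even-chromatic copy of $H$ would belong to the code, so the upper bound follows.

For the lower bound, let $c$ be a colouring of $K_n^2$ with colour set $[r]$ and no even-chromatic copy of~$H$.
Let $m$ be least such that $2^m>r^{s-1}$.
Choose $b_1,\dots,b_r\in\mathbb{F}_2^m$ in turn so that no $b_i$ is a sum of at most $s-1$ earlier vectors, the empty sum included.
This is possible because at most $r^{s-1}$ vectors are excluded at each step.
Then no non-empty set of at most $s$ of the $b_i$ has sum zero.
In any copy of $H$, between $1$ and $s$ colours appear an odd number of times.
Hence the graphs $G$ with $\sum_{e\in E(G)}b_{c(e)}=0$ form a linear $H$-code, and so $d(n,H)\ge2^{-m}\ge1/(2r^{s-1})$.
\end{proof}

\end{document}
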